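\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\bN}{\mathbf N}\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\Ci}{\mathscr C_\infty}
\newcommand{\pc}{p_{\mathrm c}}\newcommand{\sa}{\mathsf a}
\newcommand{\1}{\mathbf 1}\newcommand{\dd}{\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\tr}{tr}

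\title[Diffusion constant near the percolation threshold]
{Exact asymptotics of the diffusion constant\\ near the percolation threshold in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the random walk on the infinite cluster of bond percolation on $\Z^d$, with $d$ large, as $p$ decreases to $\pc$. We prove that the diffusion constant of the limiting Brownian motion, divided by $(p-\pc)^2$, and the effective conductivity, divided by $(p-\pc)^3$, have positive and finite limits. We also compute them: the conductivity is asymptotic to $T\theta(p)^3/(6\pi\sa^2)$, where $\theta$ is the percolation probability, $\sa$ is the amplitude of the critical volume tail, and $T$ is the ratio of squared displacement to resistance in large critical clusters. This is Flory's cycle-rank formula for the backbone.
\end{abstract}
\maketitle

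\section{Introduction}\label{s1}
Give the nearest-neighbor edges of $\Z^d$ i.i.d.\ conductances $\omega_e\in\{0,1\}$ with mean $p>\pc$. Let $\Ci$ be the infinite open component and $\theta(p):=\PP(0\in\Ci)$. The random walk on $\Ci$ attempts at each step a jump to a uniformly chosen neighbor, and makes it if the edge is open. For a.e.\ environment the walk scales to an isotropic Brownian motion $(B_t)$. This was proved in \cite{SS,BB,MP}, and by Biskup and Prescott \cite{BP} for all bounded i.i.d.\ conductances that percolate. The \emph{diffusion constant} $D(p)$, the mean squared Euclidean norm of $B_1$, is given by
\begin{equation}\label{var}
D(p)=\frac{\sigma(p)}{\theta(p)},\qquad
\sigma(p):=\inf_u\,\E\sum_{i=1}^d\omega_{0,e_i}\bigl(u(e_i)-u(0)\bigr)^2 ;
\end{equation}
see \cite[Sections~4--5]{BP}. Here $u(x)=x_1+\psi(x)$, where $\psi(x)$ is a local function of $\omega$ shifted by $x$. The number $\sigma(p)$ is the \emph{effective conductivity}. The invariance principle says that $D(p)>0$, but \eqref{var} gives little hint of its value, least of all near $\pc$.

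A short calculation suggests what to expect. Take a finite connected network with resistances $r_e$, and insert in the edges independent batteries with centered Gaussian voltages of variance $Tr_e$. Divided by $\sqrt{r_e}$, the voltages form a white noise. Multiplied by $\sqrt{r_e}$, the currents are the orthogonal projection of this noise onto the cycle space. The mean dissipated power is therefore
\begin{equation}\label{nyq}
T\,(\#\text{edges}-\#\text{vertices}+1),
\end{equation}
whatever the resistances. This is the mechanism behind Nyquist's theory of thermal noise \cite{Ny} and Flory's cycle-rank formula for rubber elasticity \cite{Fl}. In percolation, a unit field puts across each long strand a voltage equal to its displacement. In high dimensions that displacement should be nearly Gaussian, with variance proportional to the resistance. So $\sigma(p)$ should be $T$ times the number of long independent loops per site.

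Two things stand in the way. First, the true voltages sum to zero around every loop, so they are far from independent. Second, conductivity is not determined by the local geometry: cutting the lattice along a very sparse grid of hyperplanes hardly changes that geometry, yet makes $\sigma$ vanish.

The mean-field prediction $\sigma\asymp(p-\pc)^3$ goes back to de~Gennes \cite{dG}; see also Straley \cite{Str} and Stephen \cite{Ste}. Chayes and Chayes \cite{CC} proved inequalities between transport and percolation exponents. The exponents of the conductivity and the diffusivity in high dimensions are the subject of the recent work of Gu, Hutchcroft and Li \cite{GHL}, which is the closest to ours. At $\pc$ itself much more is now known. Blanc-Renaudie and Hutchcroft \cite{BH} found the scaling limit of large clusters in the resistance metric, and Cabezas, Croydon and Fribergh \cite{CCF} that of the random walk on them.

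Here we prove that the prediction drawn from \eqref{nyq} is asymptotically exact. We make no claim on the values of the exponents. What is new, to our knowledge, is the existence of the amplitudes of $\sigma$ and $D$ and the formula for them. The proof relies on the preprints \cite{BH,CCF}, through Theorem~\ref{input} below. It does not use \cite{GHL}.

\section{Main results and outline}\label{s2}
Write $|x|$ for the $\ell_\infty$ norm, $\br x:=1\vee|x|$ and $B(n):=\{x:|x|\le n\}$. Let $\eta$ be critical percolation. The word \emph{cluster} and the symbol $\lr$ refer to $\eta$ unless we say otherwise. The cluster of $x$ is $K(x)$; its graph distance is $\dd(\cdot,\cdot)$ and its effective resistance is $R(\cdot,\cdot)$. Put $\tau(x):=\PP(0\lr x)$. We assume $d\ge11$ and the two hypotheses of \cite{BH}:
\begin{itemize}
\item[(A)] $\tau(x)\|x\|_2^{d-2}$ has a positive finite limit as $|x|\to\infty$.
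\item[(B)] There is a probability measure $\nu$ such that, given $0\lr x$, the configurations seen from $0$ and from $x$ converge jointly in law to $\nu\otimes\nu$ as $|x|\to\infty$.
\end{itemize}
Both hold for all sufficiently large $d$; see \cite[Section~1.1]{CCF}.

\begin{theorem}[\cite{BH}; {\cite[Theorems~2.1 and~1.3]{CCF}}]\label{input}
Under (A) and (B) there are constants $\sa,T\in(0,\infty)$ such that the following holds.
\begin{enumerate}
\item $\PP(|K(0)|\ge n)\sim\sa n^{-1/2}$.
\item Fix $\lambda>0$ and condition on $|K(0)|\ge\lambda L^4$. Equip $K(0)$ with the metric $R/L^2$, the measure $\mu_L:=L^{-4}\sum_{x\in K(0)}\delta_x$ and the map $x\mapsto x/L$. As $L\to\infty$ it converges in law, in the rooted Gromov--Hausdorff--Prokhorov topology with a spatial map, to a spatial Brownian tree $(\mathcal T,R,\mu,X)$. Given its mass $m$, this is Aldous' continuum random tree with distances multiplied by a constant times $\sqrt m$. Given the tree, the coordinates of $X$ are independent centered Gaussian fields with $\operatorname{Var}(X^i_v-X^i_w)=T\,R(v,w)$.
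\item Let $g\ge0$ be a local function of $\eta$ with $\nu(g)>0$, and let $g(x)$ be its shift to $x$. Under the same conditioning, the Prokhorov distance between $g\mu_L/\nu(g)$ and $\mu_L$, in the metric $R/L^2$, tends to zero in probability.
\end{enumerate}
\end{theorem}

In the notation of \cite{CCF}, $\sa=C_{\rm vol}^{1/2}/C_{\rm prob}$ and $T=1/(dC_{\rm res})$. Our main result reads as follows.

\begin{theorem}\label{main}
Suppose that $d\ge11$ and that (A) and (B) hold; in particular, $d$ may be any sufficiently large integer. Then the limits
\[
\lim_{p\downarrow\pc}\frac{\theta(p)}{p-\pc},\qquad
\lim_{p\downarrow\pc}\frac{D(p)}{(p-\pc)^2},\qquad
\lim_{p\downarrow\pc}\frac{\sigma(p)}{(p-\pc)^3}
\]
exist in $(0,\infty)$. Moreover, as $p\downarrow\pc$,
\begin{equation}\label{formula}
\sigma(p)\sim\frac{T}{6\pi\sa^2}\,\theta(p)^3
\qquad\text{and}\qquad
D(p)\sim\frac{T}{6\pi\sa^2}\,\theta(p)^2 .
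\end{equation}
\end{theorem}

\begin{remark}
The constants $\sa$ and $T$ depend on $d$ and are defined by finite critical clusters alone. Thus \eqref{formula} identifies a ratio of amplitudes, $\sa^2\sigma/(T\theta^3)\to1/(6\pi)$, which does not depend on the dimension.
\end{remark}

For the proof we set
\[
s:=L^{-2},\qquad p:=\pc+(1-\pc)s,\qquad L\to\infty,
\]
and obtain $\omega$ from $\eta$ by opening each closed edge independently with probability $s$. These edges are called \emph{sprinkled}. A \emph{link} is a sprinkled edge between two distinct clusters, and its endpoints are its \emph{terminals}. The \emph{mass} of a cluster $K$ is $|K|/L^4$. In every cluster we choose, independently, a uniformly random site called its \emph{anchor}. The \emph{density} $\cD(Y)$ of a stationary quantity $Y$ attached to clusters, edges or finite patterns is $L^6$ times its expected total per lattice site. For clusters, $\cD(Y)=L^6\,\E[Y_{K(0)}/|K(0)|]$.

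Section~\ref{s3} collects percolation estimates. In Section~\ref{s4} we show that the graph of clusters and links converges locally to a random tree. Section~\ref{s5} carries out the calculation \eqref{nyq} on that tree and produces a number $\sigma_\star$. It remains to show that $L^6\sigma(p)\to\sigma_\star$. For the upper bound (Section~\ref{s6}) we pass the true current to the limit and check that no power is lost on the way. For the lower bound (Section~\ref{s7}) we show that on the backbone any potential of bounded energy is, up to a tight error, a function of the position alone. This is what excludes the hidden cuts mentioned above. It rests on an expansion property, Proposition~\ref{linking}, proved in Section~\ref{s8}.

\section{Percolation estimates}\label{s3}
We use the following known consequences of (A):
\begin{gather}
\theta(p)\asymp L^{-2},\label{theta}\\
\PP_{p'}\bigl(0\lr\partial B(n)\bigr)\le Cn^{-2}e^{-c\sqrt{\pc-p'}\,n},\qquad \pc/2\le p'\le\pc,\label{arm}\\
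\PP\bigl(x\lr y\text{ in }B(2n)\bigr)\ge cn^{2-d},\qquad x,y\in B(n).\label{CH}
\end{gather}
See \cite{BA}, \cite{KN,HMS} and \cite{CH}, respectively; $\PP_{p'}$ denotes percolation with parameter $p'$. We also use freely that the convolution of $\br\cdot^{\alpha-d}$ and $\br\cdot^{\beta-d}$ is $O(\br\cdot^{\alpha+\beta-d})$ when $\alpha,\beta>0$ and $\alpha+\beta<d$. Then
\begin{gather}
\E\bigl[|K(0)|\wedge n\bigr]\le C\sqrt n,\label{small}\\
\E\bigl[\dd(0,y)^k;\,0\lr y\bigr]\le C\br y^{2k+2-d},\qquad k=0,\dots,4,\label{length}\\
\sum_{z\in w+B(n)}\PP(0\lr y,\,0\lr z)\le Cn^2\br y^{4-d},\qquad w\in\Z^d.\label{three}
\end{gather}
The first bound follows from Theorem~\ref{input}(1). The second is the BK inequality applied to $k$ ordered sites on a geodesic, and the third is the BK inequality applied at a branch point. By \eqref{three} and Markov's inequality,
\begin{equation}\label{big}
\PP\bigl(0\lr y,\ |K(0)\cap B(ML)|\ge\lambda L^4\bigr)\le C_{\lambda,M}\,L^{-2}\br y^{4-d}.
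\end{equation}

\begin{lemma}\label{box}
There is $c_1\in(0,1/100)$ such that, with $r:=c_1L$,
\[
\PP\bigl(0\overset\omega\lr y\text{ in }B(4r)\bigr)\le C\br y^{2-d}
\quad\text{and}\quad
\PP\bigl(0\overset\omega\lr\partial B(r/2)\bigr)\le CL^{-2}.
\]
\end{lemma}

\begin{proof}
Cut a path at its sprinkled edges and apply BK. Each sprinkled edge adds a convolution with $Cs\br\cdot^{2-d}$. In the box this turns $\br y^{2-d}$ into at most $Cs\br y^{4-d}\le\frac12\br y^{2-d}$, if $c_1$ is small. So paths with $k$ sprinkled edges contribute at most $C2^{-k}\br y^{2-d}$, which gives the first bound.

Number the $\eta$-segments of a path to $\partial B(r/2)$ by $k=0,1,\dots$. For some $k$, the $k$th segment together with the next edge has diameter at least $r/(4(k+1)^2)$. The expected number of possible starting sites of that segment is at most $C2^{-k}$. By \eqref{arm}, the second probability is at most $\sum_kC2^{-k}(k+1)^4r^{-2}$.
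\end{proof}

The next lemma provides a substitute for $x_1$ with a small gradient. Its use, together with the density of the backbone, is in the spirit of \cite{CC}.

\begin{lemma}\label{lip}
There is a function $\varphi_0$ on $\Z^d$, depending on $\omega$, such that $\varphi_0(x)-x_1$ is stationary, $|\nabla\varphi_0|\le C/L$ on $\omega$-open edges, and $\PP(|\varphi_0(0)|>ML)\le CL^{-2}e^{-cM}$ for $M\ge1$.
\end{lemma}

\begin{proof}
Let $\dd_\omega$ be the graph distance in $\omega$ and put $\varphi_0(x):=\inf_z\{z_1+C_0\dd_\omega(x,z)/L\}$. Only the tail bound needs proof. If $|\varphi_0(0)|>ML$, then for some integer $k\ge\lfloor M\rfloor$ an open path of length at most $(k+1)L^2/C_0$ joins $0$ to $\partial B(kL)$. This path survives an independent thinning of $\omega$ to parameter $\pc-s$ with probability at least $e^{-C(k+1)/C_0}$. By \eqref{arm} it exists with probability at most $CL^{-2}e^{C(k+1)/C_0-ck}$. Take $C_0$ large and sum over $k$.
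\end{proof}

\section{Local limit}\label{s4}
Given $\kappa\ge0$, we define a $\sigma$-finite measure $\bN$ on rooted marked trees, whose vertices we call \emph{nodes} and whose edges we call links. The mass of the root $o$ has intensity $\frac\sa2m^{-5/2}\dd m$. A node of mass $m$ has children whose masses form a Poisson process of intensity
\[
\kappa m\,\tfrac\sa2\,(m')^{-3/2}\,\dd m'.
\]
Each node carries an independent spatial Brownian tree of its mass. In it we sample independent uniform points: an anchor, and one terminal for each incident link. The spatial maps are translated so that the anchor of $o$ is at the origin and the two terminals of each link $f$ have the same position $X_f$. This is a form of the tree growth process of \cite{AD}.

Call a cluster or node \emph{$\lambda$-regular} if its mass lies in $[\lambda,1/\lambda]$. For such a cluster $K$, let $\mathfrak B_{\lambda,n}(K)$ be the ball of radius $n$ about $K$ in the multigraph of $\lambda$-regular clusters and links. We mark it with the masses, the positions of anchors and terminals relative to the anchor of $K$ (divided by $L$), and the resistances between such points in a common cluster (divided by $L^2$).

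\begin{proposition}\label{local}
There is $\kappa\in[0,\infty)$ such that, for all $\lambda$ and $n$, every bounded continuous $F$ and every rectangle $Q\subset\R^d$,
\[
L^{6-d}\sum_{K}F\bigl(\mathfrak B_{\lambda,n}(K)\bigr)\longrightarrow
|Q|\;\bN\bigl[F(\mathfrak B_{\lambda,n}(o));\,o\text{ is $\lambda$-regular}\bigr]
\]
in $L^1(\PP)$. The sum is over $\lambda$-regular clusters anchored in $LQ$. The number of these clusters that have any given translation-invariant property (of the cluster alone, possibly depending on $L$) has variance $o(L^{2d-12})$.
\end{proposition}

\begin{proof}
We first restate Theorem~\ref{input}. Let $g_0,\dots,g_k$ be local functions and put $x_0:=0$. Let $G$ be a bounded continuous function of the mass of $K(0)$ and of the rescaled positions and resistances of $x_0,\dots,x_k$. Then
\begin{equation}\label{sample}
L^{2-4k}\,\E\Bigl[\sum_{x_1,\dots,x_k\in K(0)}G\prod_{i=0}^kg_i(x_i);\ K(0)\text{ regular}\Bigr]
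\to\prod_{i=0}^k\nu(g_i)\int_\lambda^{1/\lambda}\!\tfrac\sa2m^{k-3/2}E_m[G]\,\dd m,
\end{equation}
where $E_m$ refers to $k+1$ uniform points of the Brownian tree of mass $m$. Indeed, by translation invariance the origin may be replaced by one more uniform site of $K(0)$, and then parts (1)--(3) apply.

\emph{Step 1: a priori bounds.} An \emph{embedding} of a finite graph maps its vertices injectively to regular clusters and its edges injectively to links between the corresponding clusters. We reveal the clusters of an embedded tree one at a time, parents first. Given the union $\cA$ of those revealed, the cluster of $b\notin\cA$ is its cluster in a fresh critical configuration with $\cA$ deleted. So attaching a leaf multiplies the expected count by at most $2d\lambda^{-1}L^4s\,\PP(|K(0)|\ge\lambda L^4)=O(1)$. Embeddings of a given tree thus have bounded density. By \eqref{arm}, those using a cluster of diameter above $ML$ have density $O(M^{-2})$. In error terms we may therefore assume that all diameters are at most $ML$, and let $M\to\infty$ last.

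With this cutoff, \eqref{big} shows that the expected number of embedded paths of $k\ge2$ clusters, with $x$ in the first and $z$ in the last, is at most
\begin{equation}\label{chain}
CL^{-6}\br{x-z}^{8-d}\,\1\{|x-z|\le CL\}.
\end{equation}
Closing such a path into a cycle costs another factor $s$. Hence embedded trees within a bounded distance of a cycle of bounded length have density $o(1)$. We may discard them.

\emph{Step 2: the mean.} Let $K_q(y)$ be the set of sites joined to $y$ by an $\eta$-open path in $y+B(q)$. Consider a modified procedure in which the cluster reached by a link $(y,b)$ is grown in a fresh configuration with only $K_q(y)$ deleted, instead of $\cA$. Deleting a set $U\not\ni b$ amounts to conditioning on the cylinder event $Z_U$ that all edges touching $U$ are closed. Sum over the finitely many values of $K_q(y)-y$, and apply \eqref{sample} at each vertex. For the modified procedure, the density of embeddings of a tree $t$, as a measure on the marks, converges weakly to
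\begin{equation}\label{moments}
\kappa_q^{|E(t)|}\prod_{v\in t}\tfrac\sa2\,m_v^{\deg v-5/2}\,\dd m_v,
\qquad
\kappa_q:=\sum_{b\sim0}\sum_{U\not\ni b}\nu\bigl(K_q(0)=U\bigr)\frac{\nu(Z_{U-b})}{\PP(Z_U)},
\end{equation}
with independent Brownian trees at the vertices.

Now exchange the two procedures one vertex at a time, keeping the true one for the earlier vertices. The two clusters grown from $b$ agree unless the modified one meets $\cA\setminus K_q(y)$. By \eqref{big}, the error is at most a constant times the density of
\[
L^{-4}\sum_{y\in\text{parent}}\ \sum_{z\in\cA\setminus K_q(y)}\br{y-z}^{4-d},
\]
summed over true embeddings of the earlier vertices. By \eqref{chain}, sites $z$ outside the parent contribute $O(L^{-4}\sum_{|z|\le CL}\br z^{12-2d})=o(1)$. If $z$ is in the parent, every open path from $y$ to $z$ leaves $y+B(q)$. Repeating the proof of \eqref{big}, we bound the contribution of these $z$ by
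\[
C\sum_{w,z}\br z^{4-d}\min\bigl\{\tau(w)\tau(z-w),\,q^{-2}\bigr\}.
\]
This tends to zero as $q\to\infty$ by dominated convergence. Taking for $t$ a single edge, we see that $\kappa_q$ is a Cauchy sequence; let $\kappa$ be its limit. The true densities converge to \eqref{moments} with $\kappa$ in place of $\kappa_q$. These are the embedding intensities of $\bN$.

\emph{Step 3: the variance.} Consider pairs of embeddings whose roots are anchored in $LQ$. Overlapping pairs form embedded trees, so their expected number is $O(L^{d-6})$. For disjoint pairs repeat Step~2, growing the second root with nothing deleted. The new errors come from sites $z$ of the first embedding, which has $O(L^4)$ sites. The position of the second root is averaged over $LQ$, so these errors are of relative order
$L^4\cdot L^{-d}\sum_{|y|\le CL}\br y^{4-d}=O(L^{8-d})$.
Thus second moments factorize, and embedding sums converge in $L^1$ after division by $L^{d-6}$. For a single vertex the factorization uses no continuity of the test function, which gives the last claim of the proposition.

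\emph{Step 4.} An embedded rooted tree of depth at most $n$ is the whole ball exactly when the number $N$ of further regular neighbors of its vertices of depth less than $n$ is zero. By Bonferroni's inequalities, $\1\{N=0\}$ lies between consecutive partial sums of $\sum_k(-1)^k\binom Nk$. Each term counts embeddings of larger trees. Under $\bN$, the variable $N$ is Poisson with bounded mean, so the remainders vanish. This proves convergence on each shape of the ball. The total number of regular roots converges too, and the proposition follows.
\end{proof}

We will attach further stationary quantities, with values in $[-\infty,\infty]$, to clusters, links and terminals. By compactness, countably many of them converge along a subsequence jointly with all the balls $\mathfrak B_{\lambda,n}$. We call the resulting extension of $\bN$ a \emph{decorated limit} and keep the same letter for it. It inherits from $\Z^d$ the mass-transport principle \cite{AL}.

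\begin{lemma}\label{core}
Put $\vartheta:=\pi\kappa\sa^2$ and $h:=\kappa\vartheta$. Given the mass $m$ of the root, the number $k$ of its children whose subtrees have infinite total mass is Poisson with mean $hm$. The total mass is infinite if and only if $k\ge1$. Moreover,
\begin{equation}\label{counts}
\bN[m;\,k\ge1]=\vartheta,\qquad \bN[k;\,k\ge2]=h\vartheta,\qquad \bN(k\ge2)=h\vartheta/3.
\end{equation}
\end{lemma}

\begin{proof}
We have $\int_0^\infty\frac\sa2m^{-3/2}(1-e^{-tm})\dd m=\sa\sqrt{\pi t}$. Iterating over generations, the Laplace transform at $t>0$ of the total mass is $e^{-(t+h_t)m}$, where $h_t=\kappa\sa\sqrt{\pi(t+h_t)}$. Since $h_t\to h$ as $t\downarrow0$, the total mass is infinite with probability $1-e^{-hm}$. So $k$ is Poisson with mean $\kappa m\sa\sqrt{\pi h}=hm$, and $k\ge1$ has the same probability $1-e^{-hm}$. The first two identities follow from $\sa\sqrt{\pi h}=\vartheta$. For the third, the $h$-derivative of $\int\frac\sa2m^{-5/2}(1-e^{-hm}-hme^{-hm})\dd m$ is $\frac\sa2\sqrt{\pi h}$.
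\end{proof}

\begin{lemma}\label{thetaup}
$\limsup L^2\theta(p)\le\vartheta$. In particular, $\kappa>0$.
\end{lemma}

\begin{proof}
Let $Z_n$ be the total mass of the clusters at distance $n$ from $K(0)$ in the graph of all clusters and links. Given the first $n$ generations, $0\in\Ci$ has probability at most $2dZ_nL^4s\theta\le CZ_n$. The case $n=0$ and \eqref{small} show that roots which are not $\lambda_0$-regular contribute $O(\sqrt{\lambda_0})$ to $L^2\theta$.

Condition on a $\lambda_0$-regular root, and take any part of generation $n$, of mass $z$. By \eqref{small}, the mass $Y$ of its children satisfies $\E[Y\wedge1]\le Cz$. Its children of mass below $\lambda$ have expected total mass at most $Cz\sqrt\lambda$. A child of mass above $1/\lambda$ exists with probability at most $Cz\sqrt\lambda$. By induction on $n$, the $Z_n$ are tight, and the part of $Z_n$ not reached in $n$ steps through $\lambda$-regular clusters tends to zero in probability as $\lambda\downarrow0$, uniformly in $L$. Proposition~\ref{local} now gives
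\[
\limsup L^2\theta\le C\sqrt{\lambda_0}+\bN\bigl[m\,(1\wedge CZ_n);\,\lambda_0\le m\le1/\lambda_0\bigr].
\]
On trees of finite mass $Z_n\to0$. Let $n\to\infty$ and then $\lambda_0\downarrow0$. Positivity of $\kappa$ follows from \eqref{theta}.
\end{proof}

The \emph{core} consists of the links with infinite mass on both sides, together with their nodes. It is a locally finite tree without leaves. The root belongs to it when $k\ge2$, and then has degree $k$ in it. We write $\bE[\,\cdot\,]:=\bN[\,\cdot\,;k\ge2]$; this is a finite measure.

\begin{lemma}\label{erg}
In any decorated limit the following holds.
\begin{enumerate}
\item An event that does not depend on the choice of the root is independent of $(m,k)$ under $\bE/\bE[1]$.
\item An invariantly defined set of links of finite intensity, which contains either none or at least two of the links at each node, lies in the core.
\end{enumerate}
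\end{lemma}

\begin{proof}
For a set as in (2), take the finite measure rooted at its directed links. By mass transport, the non-backtracking random walk on the set is stationary under this measure. The masses along the walk form a stationary positive sequence, so their sum is infinite. This proves (2). For the core itself, the pairs $(m,k)$ along the walk are i.i.d.\ by the branching property. Their ergodic averages are therefore constant. Integrating these averages over the invariant event gives (1).
\end{proof}

\section{Conductivity of the limiting network}\label{s5}
A \emph{current} at a core node $v$ is a vector $i=(i_f)$ indexed by the core links at $v$, with $\sum_fi_f=0$. For a function $\alpha$ on these links put $i\cdot\alpha:=\sum_fi_f\alpha_f$, and
\begin{equation}\label{energy}
\cE_v(i):=-\tfrac12\sum_{f,g}i_fi_gR(f,g),\qquad
\cE_v^*(\alpha):=\sup_i\bigl\{2\,i\cdot\alpha-\cE_v(i)\bigr\}.
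\end{equation}
Here $R(f,g)$ is the resistance between the terminals. If $\alpha$ is defined on only some of the links, the supremum is over currents supported there. In any finite network, \eqref{energy} gives the least energy of a flow with sources $i$, and the least Dirichlet energy of a function with terminal values $\alpha$. In particular, truncating $\alpha$ does not increase $\cE_v^*$, and $(i\cdot\alpha)^2\le\cE_v(i)\cE_v^*(\alpha)$. We drop the index $v$ at the root.

A \emph{flow} is an invariant assignment $J$ of currents to the core nodes, in some decorated limit, such that $J_{v,f}=-J_{w,f}$ for each link $f=vw$, and $\bE[\cE(J)+\sum_f|J_f|]<\infty$.

\begin{lemma}\label{parts}
Let $J$ be a flow and $\psi$ an invariant real function on the links where $J\ne0$. Suppose that at each node $\psi_f=\alpha_f+\zeta_f+\mathrm{const}$, with $\bE[\cE^*(\alpha)+\sum_f|J_f\zeta_f|]<\infty$. Then $\bE[J\cdot\psi]=0$.
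\end{lemma}

\begin{proof}
Let $\psi^M$ be $\psi$ truncated at $\pm M$. Mass transport gives $\bE[J\cdot\psi^M]=0$. Since $\psi^M_f$ differs from the truncation of $\alpha_f+\mathrm{const}$ by at most $|\zeta_f|$, we have
$|J\cdot\psi^M|\le\cE(J)^{1/2}\cE^*(\alpha)^{1/2}+\sum_f|J_f\zeta_f|$.
Dominated convergence applies.
\end{proof}

\begin{proposition}\label{nyquist}
Let
\begin{equation}\label{sstar}
\sigma_\star:=\frac{Th\vartheta}6=\frac{T\vartheta^3}{6\pi\sa^2}.
\end{equation}
There is a flow $J^\star$, depending only on the undecorated marked tree, such that
\[
\bE\,\cE(J^\star)=\bE[J^\star\cdot X^1]=\sigma_\star
\quad\text{and}\quad
\bE\sum_f|J_f^\star|(1+|X_f|)<\infty .
\]
Also $\bE\,\cE^*(X^1)<\infty$, and every flow $J$ satisfies $\bE[J\cdot X^1]^2\le\sigma_\star\,\bE\,\cE(J)$.
\end{proposition}

\begin{proof}
Condition on the tree, the masses and the resistances. Let $H_v$ be the space of currents at $v$ with squared norm $\cE_v$. It has dimension $k_v-1$. Put $H:=\bigoplus_vH_v$. By Theorem~\ref{input}(2), $i\cdot X^1$ has variance $T\cE_v(i)$. Hence $i\cdot X^1=\sqrt T\,(W_v,i)$, with independent standard Gaussian vectors $W_v\in H_v$. In particular $\bE\,\cE^*(X^1)=T\,\bE[k-1]<\infty$.

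For a function $\psi$ on core links define $G\psi$ by $((G\psi)_v,i)=i\cdot\psi$. Choose invariant weights $w_f\ge1$ so large that $G\colon\ell^2(w)\to H$ is bounded. It is injective, because the core is infinite and connected. Let $U$ be the isometry in its polar decomposition, so that $P:=UU^*$ projects onto the closure of its range. Let $(e_f)$ be the standard orthonormal basis of $\ell^2(w)$, and send mass $\|(Ue_f)_v\|^2$ from link $f$ to node $v$. Each link sends mass one and node $v$ receives $\tr P_{vv}$. Therefore $\bE\tr P_{oo}=\bE[k/2]$, and \eqref{counts} gives
\[
\bE\tr(1-P)_{oo}=\bE[k/2-1]=h\vartheta/6 .
\]
This is the usual computation of the first $\ell^2$-Betti number (cf.\ \cite{AL}), which here replaces the cycle rank in \eqref{nyq}.

Set $J^\star:=\sqrt T\,(1-P)W$, each coordinate being a convergent Gaussian series. It is orthogonal to every $Ge_f$, which means that $J^\star_{v,f}=-J^\star_{w,f}$. Both $\cE(J^\star)$ and $J^\star\cdot X^1$ have conditional mean $T\tr(1-P)_{oo}$.

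To check integrability, let $r_f$ be the length of the edge ending at terminal $f$ in the subtree spanned by the $k$ core terminals. Then $\cE(i)\ge r_fi_f^2$, so $J_f^\star$ has conditional variance at most $T/r_f$. Up to a factor $\mathrm{const}\cdot\sqrt m$, the $2k-3$ edge lengths of that subtree have joint density proportional to $Se^{-S^2/2}$, where $S$ is their sum \cite{Al}. So $r_f^{-1/2}$ has $L^{3/2}$ norm $O((k/m)^{1/4})$ given $m$ and $k$. All moments of $|X_f|/m^{1/4}$ are bounded. By H\"older's inequality it suffices that
\[
\int_0^\infty m^{-5/2}\sum_{k\ge2}e^{-hm}\frac{(hm)^k}{k!}\,k\,(k/m)^{1/4}(1+m^{1/4})\,\dd m<\infty .
\]
This holds, as the integrand is $O(m^{-3/4})$ at zero and $O(m^{-5/4})$ at infinity.

Finally, let $J$ be any flow, and put $\psi^t:=(G^*G+t)^{-1}G^*W$ for $t>0$. Then $G\psi^t=P_tW$, where $P_t:=GG^*(GG^*+t)^{-1}$ increases to $P$ as $t\downarrow0$. So $\bE\|(G\psi^t-PW)_o\|^2=\bE\tr((P-P_t)^2)_{oo}\to0$. Lemma~\ref{parts} gives $\bE[J\cdot\psi^t]=0$, and hence $\bE(J_o,(PW)_o)=0$. Thus $\bE[J\cdot X^1]=\bE(J_o,J_o^\star)$, and Cauchy--Schwarz finishes the proof.
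\end{proof}

\section{Upper bound}\label{s6}
\begin{proposition}\label{upper}
$\limsup L^6\sigma(p)\le\sigma_\star$.
\end{proposition}

Let $j=\omega\nabla\varphi$ be the current of the first harmonic coordinate $\varphi$ \cite[Section~4]{BP}. It is stationary and divergence-free, and $\sigma=\E(j,j)=\E(j,\nabla x_1)$, where $(\cdot,\cdot)$ sums over the edges from $0$ to $e_1,\dots,e_d$. Truncating the stationary function $\varphi_0-x_1$ of Lemma~\ref{lip} and summing by parts, we get
\begin{equation}\label{pair}
\sigma=\E(j,\nabla\varphi_0).
\end{equation}

A \emph{backbone edge} is an $\omega$-open edge whose endpoints have edge-disjoint open paths to infinity that do not use it. This has probability at most $\theta^2$, by BK. By Menger's theorem and the maximum principle, $j$ vanishes off the backbone. So \eqref{pair} and Cauchy--Schwarz give $\sigma\le CL^{-6}$. Put $J:=Lj$ and call an edge \emph{live} if $J\ne0$ on it. Given $\omega$, which determines $j$, each open edge is sprinkled with probability $1-\pc/p\le Cs$. Hence
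\begin{equation}\label{Jbound}
\cD\bigl((J_f^2+\1\{f\text{ live}\})\,\1\{f\text{ sprinkled}\}\bigr)\le C .
\end{equation}

Short loops through sprinkled edges need separate treatment. Let $r$ be as in Lemma~\ref{box}. A \emph{pocket} of a cluster $K\subset\Ci$ is an $\omega$-component of $\Ci\setminus K$ of diameter at most $r$. Call $K$ \emph{free} if it lies in no pocket of another cluster. Its \emph{blob} then consists of $K$, its pockets and all open edges between their sites.

If $K$ lies in a pocket of $K'$, so do all pockets of $K$. Since pockets have bounded size, it follows that the blobs partition the sites of $\Ci$. Open edges between different blobs are links between free clusters; we call them \emph{outer}. For free $K$, summation by parts gives
\[
\Pi_K:=\sum_{e\in\text{blob of }K}j(e)\nabla\varphi_0(e)=\sum_{f\text{ outer at }K}J_f\,\varphi_0(y_f)/L,
\qquad\sum_{f\text{ outer at }K}J_f=0 .
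\]
Here $y_f\in K$ is the terminal, and $f$ is oriented away from $K$. Put $\Pi_K:=0$ for all other clusters. By \eqref{Jbound}, the outer links themselves contribute $O(L^{-8})$ to \eqref{pair}. Hence
\begin{equation}\label{decomp}
L^6\sigma=\cD(\Pi_K)+o(1).
\end{equation}

\begin{lemma}\label{blobs}
For $M\ge1$ and $\lambda,\rho>0$:
\begin{enumerate}
\item $\cD(|\Pi_K|\1\{\diam K>ML\})\le CM^{-1/2}$.
\item $\cD(|\Pi_K|^{4/3}\1\{\diam K\le ML\})\le C_M$.
\item Live outer links with a terminal in a cluster of mass below $\lambda$ have density at most $C\sqrt\lambda$.
\item Clusters containing sites $y,y'$ with $\dd(y,y')\ge\rho L^2$ that are joined by a sprinkled edge, or are linked to the same pocket, have density $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Cauchy--Schwarz it suffices to show that an edge $e$ at the origin is a backbone edge in such a blob with probability $O(L^{-4}/M)$. Let $E$ be the event that the endpoints of $e$ have edge-disjoint open paths to $\partial B(2r)$, inside $B(2r)$, of total length at most $ML^2$. Lemma~\ref{box} gives $\PP(E)\le CL^{-4}$. Stop two infinite paths at $\partial B(2r)$ and count their sites. This shows that $e$ is a backbone edge while $E$ fails with probability at most
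\[
C(ML^2)^{-1}\theta^2\sum_{z\in B(2r)}\br z^{2-d}\le CL^{-4}/M .
\]
On $E$, let $\gamma$ be the first such pair of paths in some fixed order. If $e$ is in the blob of $K$, then $\gamma$ meets $K$. If also $\diam K>ML$, some site of $\gamma$ has an $\eta$-open path to distance $ML/4$ using no edge of $\gamma$. Conditioning on $\gamma$ imposes a decreasing event on the remaining edges. By Harris' inequality and \eqref{arm}, such a path has conditional probability at most $CML^2/(ML)^2=C/M$.

(2) Call two distinct links at $K$ \emph{separated} if their far terminals have edge-disjoint open paths, off $K$, to distance $r/2$. Given $K$, two specified edges are separated links with probability at most $CL^{-8}$. The far terminal of an outer link has such a path. So if two outer links are not separated, their far terminals are connected off $K$ within distance $2r$. By Lemma~\ref{box}, two specified edges at $y,y'\in K$ are thus outer links with conditional probability at most $CL^{-8}+CL^{-4}\br{y-y'}^{2-d}$.

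Let $Y_K:=\sum_{f\ne f'}(\dd(y_f,y_{f'})/L^2)^4$, summed over outer links at $K$. By \eqref{length},
\[
\cD\bigl(Y_K\1\{\diam K\le ML\}\bigr)\le CL^6\sum_{|y|\le ML}\bigl(L^{-8}+L^{-4}\br y^{2-d}\bigr)L^{-8}\br y^{10-d}\le C_M .
\]
Subtract from $\varphi_0(y_f)$ its average over $f$ and apply Cauchy--Schwarz twice. This gives $|\Pi_K|\le C(\sum_fJ_f^2)^{1/2}Y_K^{1/4}$. Now use \eqref{Jbound} and H\"older's inequality.

(3) If $K$ has a live link, there are two edge-disjoint open paths from $K$ to infinity. Keep their parts after the last visits to $K$. For an outer link $f$ at $K$, follow its path to distance $r/2$. If it meets one of these two parts, continue along the first one met. This shows that $f$ belongs to a separated pair. The density in question is therefore at most $CL^6L^{-8}\,\E[|K(0)|;|K(0)|<\lambda L^4]\le C\sqrt\lambda$.

(4) By \eqref{length} with $k=3$, $\PP(0\lr y,\,\dd(0,y)\ge\rho L^2)\le C_\rho L^{-6}\br y^{8-d}$. By Lemma~\ref{box}, the density is at most $C_\rho(s+s^2\sum_y\br y^{10-2d})=O(L^{-2})$.
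\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
Take a subsequence along which $L^6\sigma$ tends to its upper limit $\bar\sigma$. Reset $J$ to zero on links that are not outer. Pass to a decorated limit which includes $J$, the increments $\alpha$ of $\varphi_0/L$, the values $\psi$ of $(\varphi_0-x_1)/L$ at terminals, and the other quantities used below.

\emph{The limit $J$ is a flow.} Consider a $\lambda_0$-regular root. By Lemma~\ref{blobs}(3) and the volume tail, with probability tending to one as $\lambda\downarrow0$ all its live outer links lead to $\lambda$-regular clusters. So the limiting currents sum to zero at each node, and $\Pi_K$ converges to $J\cdot\alpha$, given the tightness of $\alpha$ shown below. By \eqref{Jbound}, the support of $J$ has finite intensity and $\sum_f|J_f|$ is integrable. By Lemma~\ref{erg}(2), the support lies in the core.

For free $K$, the restriction of $j$ to the $\eta$-open edges of $K$ has sources at the endpoints of sprinkled edges. Those not due to outer links split into groups with zero sum: one group for each pocket, and one for each sprinkled edge inside $K$. By \eqref{Jbound}, their total absolute strength is $O(1/L)$ in probability. By Lemma~\ref{blobs}(4), the groups have resistance diameters $o(L^2)$, uniformly, in probability. So these sources can be cancelled by a flow in $K$ of energy $o(1)$. Thomson's principle and Fatou's lemma give
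\begin{equation}\label{lsc}
\bE\,\cE(J)\le\bar\sigma .
\end{equation}

\emph{Replacing $\alpha$ by $X^1$.} Lemma~\ref{lip} shows that $(\varphi_0-x_1)/L$ is tight at the anchor of a regular cluster. Given $K$, a site is the terminal of an outer link with probability $O(L^{-4})$. So by \eqref{length} and \eqref{arm}, these terminals are within graph distance $O(L^2)$ of the anchor, in probability. Hence $\alpha$ and $\psi$ are tight on outer links.

Every self-avoiding path in $K$ between terminals of live links consists of backbone edges, by Menger's theorem. Only edges on such paths matter for the least energy of a function with given values at those terminals. That energy is thus at most $CL^{-2}$ times the number of backbone edges in $K$, a quantity of bounded density. So $\bE\,\cE^*(\alpha)<\infty$, with $\alpha$ restricted to the support of $J$. Lemma~\ref{parts} gives $\bE[J\cdot\alpha]=\bE[J\cdot X^1]$.

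\emph{Conclusion.} Clusters that have a live outer link and are not $\lambda$-regular have density $O(\sqrt\lambda)$. Together with Lemma~\ref{blobs}(1--2), this provides the uniform integrability needed to pass to the limit in \eqref{decomp}. So $\bar\sigma=\bE[J\cdot\alpha]=\bE[J\cdot X^1]$. Proposition~\ref{nyquist} and \eqref{lsc} now give $\bar\sigma^2\le\sigma_\star\bar\sigma$.
\end{proof}

\section{Lower bound and proof of the main theorem}\label{s7}
We now work on a larger scale $\ell:=\lfloor L/\sqrt\delta\rfloor$, with $\delta$ small. Given $M$, a \emph{hub} is a cluster $H$ such that
\[
\ell^4\le|H|\le2\ell^4,\quad \diam H\le M\ell,\quad \max_{x,y\in H}R(x,y)\le M\ell^2,\quad \sum_{x,y\in H}\br{x-y}^{2-d}\le M\ell^4 .
\]
There are $(c_0+o(1))\ell^{-6}$ clusters per site that obey the first condition, where $c_0:=\bN(1\le m\le2)$. The fraction of them that are not hubs tends to zero as $M\to\infty$, uniformly in large $\ell$. This follows from Theorem~\ref{input}(2) and, for the last condition, from \eqref{big} and Markov's inequality.

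\begin{proposition}\label{linking}
Let $\beta,\gamma>0$ and $M\ge1$. For every sufficiently small $\delta$ there is $c>0$ such that, for large $L$, the following has probability at least $1-\gamma$. For any two disjoint families $S,S'$ of at least $\beta\ell^{d-6}$ hubs anchored in $B(3\ell)$, the box $\Lambda:=B(2(M+4)\ell)$ contains at least $c\ell^{d-6}$ edge-disjoint $\omega$-open subgraphs, each of which joins an anchor of $S$ to an anchor of $S'$ with effective resistance at most $\ell^2/c$.
\end{proposition}

The proof is deferred to Section~\ref{s8}. Fix test functions $u=u_L$ in \eqref{var} with energy at most $\sigma+o(L^{-6})$. We first extract from $u$ a coarse potential on $\R^d$.

Fix $\beta\in(0,c_0/100)$. Choose $M$ so that, among the clusters of size in $[\ell^4,2\ell^4]$, fewer than $\beta\ell^{-6}$ per site are not hubs. Partition $\Z^d$ into blocks $Q_v$ of side $\ell$, with an independent uniform shift. Call $v$ \emph{good} if $Q_v$ and each neighboring block anchor at least $c_0\ell^{d-6}/2$ hubs, and the event in Proposition~\ref{linking}, translated to a corner of $Q_v$, occurs. The range of dependence of these events depends only on $M$. By Propositions~\ref{local} and~\ref{linking}, their probability is as close to one as we wish once $\delta$ is small and $L$ is large. We choose $\delta=\delta(\beta)$ so that:
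\begin{itemize}
\item[(i)] The good sites have a unique infinite component, which contains a given site with probability at least $1-\beta$. Let $\pi(v)$ be its site closest to $v$, with lexicographic tie-breaking. For $w\sim v$, the sites $\pi(v)$ and $\pi(w)$ are joined by a good path within distance $\varrho_v$ of $v$, where $\PP(\varrho_v>n)\le Ce^{-cn}$ uniformly in $L$.
\item[(ii)] A node with mass in $W_\beta:=[\delta^{-2},2\delta^{-2}]$ is in the core with probability at least $3/4$.
\end{itemize}
Property (i) is the standard Peierls estimate for finitely dependent percolation; cf.\ \cite{AP} and \cite[Section~3]{BP}.

Let $m_v$ be the lower median of $u$ over the anchors of hubs in $Q_v$. Let $E_v$ be $\ell^{6-d}$ times the energy of $u$ in the translate of $\Lambda$, so that $\E E_v\le C_\beta$. Suppose $v$ is good, and consider the hubs of $Q_v$ and its neighbors. Take for $S$ and $S'$ the $\lceil\beta\ell^{d-6}\rceil$ hubs with the lowest and the highest values of $u$. If the gap between them is $t$, then $\ell^{d-6}E_v\ge c^2\ell^{d-8}t^2$. Therefore
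\begin{equation}\label{poinc}
|m_w-m_v|\le C_\beta\ell E_v^{1/2}\ \ (w\sim v),\qquad
|u(\text{anchor of }H)-m_v|\le C_\beta\ell E_v^{1/2},
\end{equation}
the latter for all but $2\beta\ell^{d-6}$ of these hubs $H$.

Similarly, all but $\beta\ell^{d-6}$ of these hubs lie in one $\omega$-component, since otherwise they could be split into two large unconnected families. The component is the same for adjacent good sites. So it is $\Ci$ when $\pi(v)=v$.

Define $\Phi^\beta(y):=m_{\pi(v)}/L$ when $Ly$ lies in block $v$. By (i) and \eqref{poinc}, its increment between adjacent blocks is at most $C_\beta\sum_{|x-v|\le\varrho_v}E_x^{1/2}$. By H\"older's inequality this is bounded in $L^{3/2}$. Also $\Phi^\beta(x/L)-x_1/L$ is stationary and integrable. So in any subsequential limit
\begin{equation}\label{field}
\E\bigl|\Phi^\beta(y)-\Phi^\beta(0)\bigr|\le C_\beta(1+|y|),\qquad
\E\bigl[\Phi^\beta(y)-\Phi^\beta(0)\bigr]=y_1 .
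\end{equation}

Take a decorated limit that includes the following, for a sequence of values $\beta\downarrow0$ starting at some $\beta_0$: the energy of $u$ in each cluster, the increments $\alpha$ of $u/L$, the values $\psi^\beta$ of $u/L-\Phi^\beta$ at anchors and terminals, and membership in $\Ci$. Include also the \emph{block data} seen from the anchor. By this we mean the grids, the indicators of $\pi(v)=v$, the numbers $E_v$, the increments of $\Phi^\beta$ and the differences $\Phi^\beta-\Phi^{\beta_0}$.

\emph{The block data are independent of the undecorated tree, and have the same limit law $\PP$ as when seen from the origin.} To see this, condition on finitely many of the grids. Apart from the location within the cell, the block data are the same for all anchors in a cell of their common refinement. The sums in Proposition~\ref{local}, over rectangles in such a cell, converge in $L^1$ to constants.

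Let $\cI_\beta$ be the event that $\psi^\beta$ is infinite at the root, or that the root is not marked as belonging to $\Ci$. It does not depend on the choice of the root. Indeed, $\Phi^\beta$ has finite increments, and so does $u/L$, because energies and resistances are finite.

\begin{lemma}\label{tight}
$\bE[\1_{\cI_{\beta_0}}]=0$.
\end{lemma}

\begin{proof}
Let $\Omega_\beta$ be the event that $\pi(v)=v$ for the block $v$ of the root's anchor. By Proposition~\ref{local}, the numbers of hubs, and of clusters with mass in $W_\beta$, in a block are concentrated. Counting the exceptional clusters described above, we get
\begin{equation}\label{cond}
\bN\bigl(\cI_\beta\,\big|\,m\in W_\beta,\ \text{block data}\bigr)\le5\beta/c_0\qquad\text{on }\Omega_\beta .
\end{equation}
Since $\PP(\Omega_\beta)\ge1-\beta$, property (ii) and Lemma~\ref{erg}(1) give $\bE[\1_{\cI_\beta}]\le C\beta$, with $C$ independent of $\beta$.

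Let $\cJ$ be the event that $\Phi^\beta-\Phi^{\beta_0}$ is infinite. It is a translation-invariant event of the block data. Condition on $m\in W_{\beta_0}$ and on block data in $\cJ\cap\Omega_{\beta_0}$. By \eqref{cond} and (ii), with probability at least $1/2$ the root is in the core and $\cI_{\beta_0}$ fails. In that case $\cI_\beta$ occurs. Lemma~\ref{erg}(1) therefore gives $\PP(\cJ\cap\Omega_{\beta_0})\le C\beta$. By translation invariance and (i),
\[
\PP(\cJ)\le C(2n+1)^d\beta+Ce^{-cn},\qquad n\ge1,
\]
with constants independent of $\beta$. So $\PP(\cJ)\to0$ as $\beta\downarrow0$. Since $\cI_{\beta_0}\subset\cI_\beta\cup\cJ$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every sequence $L\to\infty$ has a subsequence with a decorated limit as above. By Lemma~\ref{tight}, $\psi^{\beta_0}$ is finite on the core. It takes the same value at both terminals of a link, since the energy of $u$ on that link is tight. At the root,
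\[
\psi^{\beta_0}_f=\alpha_f-\bigl(\Phi^{\beta_0}(X_f)-\Phi^{\beta_0}(0)\bigr)+\mathrm{const}.
\]
Dirichlet's principle in each cluster and Fatou's lemma give $\bE\,\cE^*(\alpha)\le\liminf L^6\sigma$. The field $\Phi^{\beta_0}$ is independent of $(J^\star,X)$. So by \eqref{field} and Proposition~\ref{nyquist}, Lemma~\ref{parts} applies to $J^\star$ and $\psi^{\beta_0}$. It yields
\[
\bE[J^\star\cdot\alpha]=\bE\bigl[J^\star\cdot\Phi^{\beta_0}(X)\bigr]=\bE[J^\star\cdot X^1]=\sigma_\star .
\]
Cauchy--Schwarz gives $\sigma_\star^2\le\sigma_\star\liminf L^6\sigma$. With Proposition~\ref{upper} this proves $L^6\sigma\to\sigma_\star$.

Almost every tree of infinite mass has a nonempty core, so by Lemma~\ref{tight} it is marked as belonging to $\Ci$. Fatou's lemma and \eqref{counts} give $\liminf L^2\theta\ge\vartheta$. By Lemma~\ref{thetaup}, $L^2\theta\to\vartheta>0$. Since $L^{-2}=(p-\pc)/(1-\pc)$, the theorem follows from \eqref{var} and \eqref{sstar}.
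\end{proof}

\section{Connections between hubs}\label{s8}
It remains to prove Proposition~\ref{linking}. As in the sprinkling argument of \cite{AKS}, we take a union bound over $S$ and $S'$. There are too many choices for a direct attack, so we pass to a sparse random sample of the hubs. We then join the sampled hubs through a second sample of clusters, much larger than the first but still sparse.

\begin{proof}[Proof of Proposition~\ref{linking}]
We choose a large constant $A$, then a small $\delta'$, and then $\delta\le\delta'$. Constants $c_i$ and $C$ may depend on $\beta,\gamma,M$, but not on $\delta$ or $\delta'$.

Mark each site of $\Lambda$ independently with probability $\delta\ell^{-4}$. A hub anchored in $B(3\ell)$ is \emph{sampled} if it contains a marked site. Let $z_1,\dots,z_n$ be independent uniform sites of $\Lambda$, with $n:=\lfloor\delta'\ell^{d-4}\rfloor$. Let $\cA_t$ be the union of the clusters of all marked sites and of $z_1,\dots,z_t$. By (A) and \eqref{three},
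\begin{equation}\label{occ}
\begin{gathered}
\PP(y\in\cA_0)\le C\delta\ell^{-2},\qquad\PP(y\in\cA_n)\le C\delta'\ell^{-2},\\
\PP(y\in\cA_0,\ y\lr x)\le C\delta\ell^{-2}\br{x-y}^{4-d}.
\end{gathered}
\end{equation}
By BK, these bounds multiply for sites required to lie in distinct clusters. By Markov's inequality, with probability at least $1-\gamma/5$ there are at most $C\delta\ell^{d-6}$ sampled hubs. Call a pair of disjoint families of sampled hubs \emph{admissible} if each has at least $n_0:=\beta\delta\ell^{d-6}/8$ members.

\emph{Step 1: paths that avoid two hubs.} Let $\eta'$ be an independent critical configuration, with expectation $\E'$. A \emph{route} between distinct sampled hubs $H,H'$ is a pair of lattice edges $(y,b)$, $(y',b')$ with $y\in H$ and $y'\in H'$, such that $b$ and $b'$ are joined in $\eta'$ inside $\Lambda\setminus(H\cup H')$.

Let $H_0$ be the set of $x\in H$ with $\sum_{x'\in H}\br{x-x'}^{2-d}\le2M$. Then $|H_0|\ge\ell^4/2$. Comparing $y$ with the nearest site of $H_0$ shows that $\sum_{x\in H_0}\tau(x-y)\le C$ for every $y$. Suppose that $H$ and $H'$ are not adjacent. Cut an $\eta'$-open path in $\Lambda$ from $x\in H_0$ to $x'\in H_0'$ at its last visit to $H$, and at its first visit to $H'$ after that. Apply BK, sum over $x$ and $x'$, and use \eqref{CH}. This gives
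\[
\E'\bigl[\#\text{routes between $H$ and $H'$}\bigr]\ge c_2\ell^{10-d}.
\]
By \eqref{occ}, the expected number of adjacent pairs of sampled hubs is $O(\ell^{d-4})=o(n_0^2)$. So with probability $1-o(1)$, every admissible pair has at least $c_3\delta^2\ell^{d-2}$ routes in $\E'$-mean.

\emph{Step 2: discarding atypical routes.} For each route fix a shortest path $\Gamma$ from $b$ to $b'$ as in the definition. Discard the route if
\begin{itemize}
\item[(a)] $\Gamma$ is longer than $A\ell^2$; or
\item[(b)] fewer than $\ell^4/A$ sites are joined to $b$ by $\eta'$ inside $\Lambda$; or
\item[(c)] more than $A\delta\ell^2$ oriented edges lead from sampled hubs to the $\eta'$-cluster of $b$.
\end{itemize}
We bound the expected number of discarded routes, summed over all pairs of sampled hubs. The sites $y,y'$ lie in distinct sampled hubs with probability at most $C\delta^2\ell^{-4}$. Counting the sites of $\Gamma$ as in \eqref{length}, case (a) contributes at most $C\delta^2\ell^{d-2}/A$. By \eqref{small}, case (b) contributes at most $C\delta^2\ell^{d-2}/\sqrt A$.

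For (c), count routes together with a third edge $(y'',b'')$ of the kind described. By \eqref{three} and \eqref{occ}, their expected number is at most $C\delta^3\ell^d$ when $y''$ lies in a third hub. It is at most $C\delta^2\ell^{d-2}\sum_x\br x^{8-2d}$ when $y''\in H\cup H'$. So for large $L$, case (c) contributes at most $C\delta^2\ell^{d-2}/A$.

Fix $A$ large. By Markov's inequality, with probability at least $1-\gamma/5$ every admissible pair retains at least $\frac12c_3\delta^2\ell^{d-2}$ routes in $\E'$-mean.

\emph{Step 3: avoiding all revealed clusters.} A \emph{seeded route} is a retained route together with a site $z$ joined to $b$ by $\eta'$ inside $\Lambda$. Fix an open path $\Gamma_z$ in $\Lambda$ from $z$ to $\Gamma$, meeting $\Gamma$ only at its endpoint $w$. By (b), every admissible pair has at least $c_3\delta^2\ell^{d+2}/(2A)$ seeded routes in $\E'$-mean. Let $V_t(S,S')$ be the $\E'$-mean number of those for which $\Gamma\cup\Gamma_z$ avoids $\cA_t$. It is nonincreasing in $t$.

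Suppose $x\in(\Gamma\cup\Gamma_z)\cap\cA_n$. Cut the paths at $w$ and $x$ into four edge-disjoint pieces. Summing $\tau$ over an endpoint in $\Lambda$ gives $O(\ell^2)$. So by \eqref{occ}, the case $x\notin H\cup H'$ accounts for an expected total of at most
\[
C\ell^d\,\ell^8\,(\delta\ell^{-2})^2\,\delta'\ell^{-2}=C\delta'\delta^2\ell^{d+2}
\]
seeded routes. If $x\in H$, then $x\in\Gamma_z$, and the expected total is at most
\[
C\ell^d\,\ell^4\,(\delta\ell^{-2})^2\sum_{w,x}\tau(w)\tau(x-w)\br x^{4-d}\le C\delta^2\ell^d .
\]
The same holds for $H'$. Fix $\delta'$ small. Outside a further event of probability $\gamma/5$,
\begin{equation}\label{V}
V_n(S,S')\ge\frac{c_3}{4A}\,\delta^2\ell^{d+2}\qquad\text{for all admissible }(S,S').
\end{equation}

\emph{Step 4: the union bound.} First reveal the marked sites, with their clusters and anchors. At step $t$ reveal $z_t$. If $z_t\notin\cA_{t-1}$, reveal also $K(z_t)$ and the sprinkled edges between it and the sampled hubs. Call the step a \emph{success} for $(S,S')$ if this new cluster has a link to $S$ and a link to $S'$ whose terminals are joined in $K(z_t)\cap\Lambda$ by a path of length at most $A\ell^2$.

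Given the past, the new cluster has the law of the $\eta'$-cluster of $z_t$ with $\cA_{t-1}$ deleted. Consider a seeded route with $z=z_t$ that is counted in $V_{t-1}$. By (c), with probability at least $s^2(1-s)^{A\delta\ell^2}$ its two edges are the only sprinkled edges between the new cluster and the sampled hubs. These events are disjoint for different routes. As $s\delta\ell^2\to1$, the conditional probability of success is at least
\[
e^{-2A}s^2\,V_{t-1}(S,S')/|\Lambda| .
\]
On the event \eqref{V} this is at least $c_4\ell^{-2}$ for all $t\le n$, where $c_4$ does not depend on $\delta$ or $\delta'$. By the Chernoff bound for adapted indicators, the probability that \eqref{V} holds and a given admissible pair has fewer than $c_4\delta'\ell^{d-6}/4$ successes is at most $\exp(-c_4\delta'\ell^{d-6}/8)$. There are at most $\exp(C\delta\ell^{d-6})$ admissible pairs. For small $\delta$ we conclude that, with probability at least $1-3\gamma/5-o(1)$, every admissible pair has more than $n_0$ successes.

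\emph{Step 5: removing the sampling.} Let $S,S'$ be families as in the proposition, chosen as functions of $\eta$, $\omega$ and the anchors; we take a pair that violates the conclusion if there is one. The marks are independent of this choice, and each hub is sampled independently with probability at least $\delta/2$. So with probability $1-o(1)$ both families contain at least $2n_0$ sampled hubs.

Now select triples consisting of a sampled hub of $S$, a successful cluster linked to it, and a sampled hub of $S'$ linked to that cluster, never using a cluster twice. While fewer than $n_0$ triples have been selected, the unused sampled hubs form an admissible pair, and Step~4 supplies an unused successful cluster. We obtain at least $n_0$ triples. In each, the two hubs, the two links and the short path form an open subgraph of $\Lambda$. The resistance between its two anchors is at most $(2M+A)\ell^2+2$, and the subgraphs are edge-disjoint. For small $c$ this is the required conclusion. Hence a violating pair exists with probability at most $3\gamma/5+o(1)$.
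\end{proof}

\end{document}
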